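\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{teo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lema}{Lemma}[section]

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\In}{\operatorname{In}}

\begin{document}
\title[Foliations with only Divergent Separatrices]
{Holomorphic Foliations with only Divergent Separatrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A separatrix of a germ of foliation is an invariant subvariety with the dimension of the leaves. We show that the existence of a formal separatrix does not imply the existence of a convergent one, in any ambient dimension greater than two and for any dimension of the leaves. The main example is an explicit polynomial codimension one foliation on $(\mathbb{C}^3,0)$ with a single formal invariant surface, which diverges. It is the pull-back of a plane foliation by a rational map that retains the weak separatrix of a saddle-node and discards all the other invariant branches. With the same map, we prove that the existence of an invariant surface is not preserved by the automorphisms of the field of complex numbers.
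\end{abstract}

\maketitle

\section{Introduction}
Ren\'e Thom asked whether a germ of codimension one holomorphic foliation has an invariant hypersurface. His problem has a formal part, which is to find such a hypersurface with formal power series, and an analytic part, which is to pass from a formal solution to a convergent one. In this paper we answer the second part in the negative:

\begin{teo}
\label{teo:main}
Put $f=xy^2$, $g=x^3+y^3z$ and $h=x^2+y^4$. The foliation on $(\C^3,0)$ given by
$$
f(fh+g^2)\,df+(fh^2+g^2h-f^2g)\,dg-(f^3+fgh+g^3)\,dh
$$
has exactly one formal invariant surface, and this surface is divergent.
\end{teo}

Surfaces are understood to be irreducible. The one in the statement has an equation $y^2+x^3+\cdots=0$, and ``divergent'' means that it has no convergent equation. Divergent separatrices have been familiar since Euler's equation. The point here is that no convergent separatrix comes with the divergent one.

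A convergent separatrix always exists in dimension two, by Camacho-Sad's theorem \cite{Cam-S}. The same is true for non-dicritical codimension one foliations, by Cano-Cerveau \cite{Can-C} and Cano-Mattei \cite{Can-M}, and Spicer-Svaldi \cite{Spi-S} have obtained separatrices for the log canonical ones on $(\C^3,0)$. In the opposite direction, there are codimension one foliations without separatrix, due to Jouanolou \cite{Jou}, and vector fields without separatrix, due to G\'omez-Mont and Luengo \cite{Gom-L}; see \cite{Lue-O} for higher dimension. In these examples the obstruction is algebraic, and it excludes formal separatrices as well. One could then expect every obstruction to be formal, as it is for holomorphic first integrals in codimension one, by Mattei-Moussu's theorem \cite{Mat-M}. We have not seen this expectation stated as a conjecture, but to our knowledge the question was undecided.

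The closest negative results that we know concern neighbouring problems. Risler \cite{Ris} and Mol-Sanz \cite{Mol-S} give real analytic vector fields whose only real formal separatrix diverges; these fields do have convergent complex separatrices. Belotto da Silva, Klime\v s, Rebelo and Reis \cite{BKRR} answer a question of Cerveau with a vector field that has formal first integrals and no holomorphic one. For separatrices, we settle the question in all the dimensions:

\begin{teo}
\label{teo:ranks}
Let $n\geq 3$ and $1\leq r\leq n-1$. There is a polynomial foliation of dimension $r$ on $\C^n$ whose germ at the origin has a formal separatrix and has no convergent separatrix. When $r=1$, it can be chosen with an isolated singularity.
\end{teo}

We also show that the analytic obstruction is transcendental. Let the automorphisms of the field $\C$ act on the coefficients of polynomial one-forms. The next result implies that no condition preserved by this action can characterize the existence of an invariant surface.

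\begin{teo}
\label{teo:galois}
There are two polynomial codimension one foliations on $\C^3$, conjugate by an automorphism of the field $\C$, such that the first one has a convergent invariant surface at the origin and the second one has none.
\end{teo}

Let us describe the construction. We take a foliation of $\mathbb{P}^2_\C$ with a saddle-node and without invariant algebraic curves, and we pull it back by $[f:g:h]$. After blowing-up the line $x=y=0$, this map is holomorphic along the fiber of the origin, except at one point $p$, where it is homogeneous in suitable coordinates. An invariant surface through $p$, other than the exceptional divisor, would leave an algebraic trace on the dicritical component over $p$. We rule this out in Section \ref{sec:point}, refining Jouanolou's argument. The surfaces that avoid $p$ are closed, as in the prolongation argument of \cite{Can-C}, and they come from the separatrices of the saddle-node. Now, the point $p$ corresponds to the direction of the strong separatrix. Hence only the weak one remains, as we see in Section \ref{sec:weak}.

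Theorem \ref{teo:galois} is proved in Section \ref{sec:galois} by varying the plane foliation. In Section \ref{sec:fields} we deal with vector fields and we deduce Theorem \ref{teo:ranks}.

\section{Preliminaries}
We collect here the notions and the elementary facts that we need. The reader may consult \cite{CCD, Mat-M} for foliations and \cite{Tou} for power series rings.

A \emph{formal subvariety} of $(\C^n,0)$ is a prime ideal of $\C[[x_1,\ldots,x_n]]$. It is \emph{convergent} if it is generated by convergent series, and \emph{divergent} otherwise. The irreducible formal factors of a convergent series are convergent, up to units. The ideal of a Weierstrass polynomial is convergent if and only if the coefficients of the polynomial are so. An \emph{arc} is a nonzero element $\gamma$ of $(\tau\C[[\tau]])^n$. We use the formal curve selection lemma in the following form: if $n\geq 2$ and an irreducible series $F$ does not divide $G$, there is an arc with $F(\gamma)=0$ and $G(\gamma)\neq0$.

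\begin{defin}
Let $\mathcal F$ be a holomorphic foliation of dimension $r$ on $(\C^n,0)$. A \emph{formal separatrix} of $\mathcal F$ is a formal subvariety of dimension $r$, not contained in the singular locus, whose ideal is stable under the vector fields tangent to $\mathcal F$.
\end{defin}

Suppose that $\mathcal F$ is given by an integrable one-form $\varpi$ whose coefficients have no common factor. The formal separatrices, or \emph{formal invariant hypersurfaces}, are then defined by the irreducible series $F$ that divide $\varpi\wedge dF$. If $\mathcal F$ is given by a vector field $X$ with an isolated zero, they are the curves parametrized by arcs with $X(\gamma)\wedge\gamma'=0$.

\begin{rem}
\label{rem:factors}
Let $\eta$ be any one-form. If $F\neq 0$ divides $\eta\wedge dF$, then each irreducible factor $F_1$ of $F$ divides $\eta\wedge dF_1$. It suffices to write $F=F_1^kF_2$, with $F_2$ prime to $F_1$, and to apply Leibniz' rule.
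\end{rem}

The following dichotomy is the one used by Ilyashenko \cite{Ily} and P\'erez-Marco \cite{Per} in the theory of normal forms. Residual sets are meant in the sense of Baire.

\begin{lema}
\label{lema:dichotomy}
Consider a series $\sum_{k\geq1}p_k(a)t^k$, where $p_k:\C^N\to\C^m$ is polynomial of degree at most $k$. Either it diverges for every $a$ in a residual subset of $\C^N$, or there is $M>0$ such that
$$
|p_k(a)|\leq M^k(1+|a|)^k,\quad \text{for all } k \text{ and } a.
$$
In the second case, the series and its derivatives with respect to $a$ converge for every $a\in\C^N$.
\end{lema}

\begin{proof}
The set of convergence is the union of the closed sets $\{a;\ |p_k(a)|\leq j^k \text{ for all } k\}$, for $j\in\mathbb N$. If it is not meagre, one of them contains a closed ball, with center $a_0$ and radius $\rho$. The maximum principle, applied outside the ball on each line through $a_0$, gives $|p_k(a)|\leq j^k\max\{1,|a-a_0|/\rho\}^k$. The assertion on the derivatives follows from Cauchy's inequalities.
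\end{proof}

Following \cite{Can-R}, a codimension one foliation is \emph{complex hyperbolic} when none of its pull-backs to $(\C^2,0)$ is a saddle-node. The next statement is probably known to the specialists. We do not use it later, but it shows that saddle-nodes cannot be avoided in Theorem \ref{teo:main}.

\begin{prop}
A codimension one foliation on $(\C^n,0)$ has finitely many divergent separatrices. It has none if it is complex hyperbolic.
\end{prop}

\begin{proof}
Take a finite or countable family $\{F_i\}$ of distinct divergent separatrices. In generic linear coordinates, we may assume that the $F_i$ are Weierstrass polynomials in $x_n$ and that $\varpi(\partial/\partial x_n)\neq0$. Put $\iota(t,x_n)=(ta,x_n)$, with $a\in\C^{n-1}$. By Lemma \ref{lema:dichotomy}, we can choose $a$ such that $\iota^*\varpi\neq0$ and the polynomials $F_i\circ\iota$ are divergent, with nonzero pairwise resultants. By Remark \ref{rem:factors}, they provide distinct divergent separatrices of the plane foliation given by $\iota^*\varpi$. Each of these is the image of the weak separatrix of a saddle-node in the reduction of singularities of that foliation. Both assertions follow.
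\end{proof}

\section{Admissible Forms}
A \emph{projective form of degree $d$} is a one-form $\Omega$ in the variables $U,V,W$ that vanishes on the radial vector field and whose coefficients are homogeneous polynomials of degree $d+1$. In the affine coordinates $u=U/W$ and $v=V/W$ we have
$$
\Omega=W^{d+2}\omega,\qquad \omega=A(u,v)\,du+B(u,v)\,dv.
$$
An \emph{algebraic solution} of $\Omega$ is a nonconstant homogeneous polynomial $P$ that divides $\Omega\wedge dP$. When $P$ is irreducible, this means that $\Omega$ restricts to zero on the curve $P=0$ of $\mathbb{P}^2_\C$.

Assume that $A$ and $B-u$ have order at least two at the origin, and denote by $-c$ the coefficient of $v^2$ in $B$. The equation
\begin{equation}
\label{eq:weak}
A(\psi,v)\,\psi'+B(\psi,v)=0
\end{equation}
determines recursively a unique series $\psi(v)=cv^2+\cdots$ of order at least two. We call it the \emph{weak solution} of $\Omega$.

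\begin{defin}
A projective form $\Omega$ is \emph{admissible} if it has no algebraic solution, the polynomials $A$ and $B-u$ have order at least two at the origin and $c\neq0$.
\end{defin}

For an admissible form, the polynomials $A$ and $B$ are coprime and the origin is a saddle-node. It has two formal separatrices. The strong one is convergent, nonsingular, tangent to $v=0$ and of Camacho-Sad index zero. The weak one is $u=\psi(v)$.

Our basic example is the projective form of degree two
$$
\Omega_0=U(UW+V^2)\,dU+(UW^2+V^2W-U^2V)\,dV-(U^3+UVW+V^3)\,dW,
$$
whose affine expression is $u(u+v^2)\,du+(u+v^2-u^2v)\,dv$. It was found by Cerveau, D\'eserti, Garba Belko and Meziani \cite{CDGM}, who proved that it has a single singular point and no algebraic solution. We recover the last fact from the divergence.

\begin{lema}
\label{lema:omega0}
The form $\Omega_0$ is admissible and its weak solution diverges.
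\end{lema}

\begin{proof}
We look for $\psi$ in the form $-v^2(1+Z(\zeta))$, where $\zeta=-v^3$ and $Z=\sum_{k\geq1}Z_k\zeta^k$. Equation \ref{eq:weak} becomes
$$
Z=\zeta(1+Z)\big((1+Z)(1+2Z)+3\zeta ZZ'\big).
$$
Thus $Z_1=1$ and all the $Z_k$ are nonnegative. The term $3\zeta^2ZZ'$ gives $Z_{k+2}\geq 3kZ_k$, and hence $\psi$ diverges.

The origin is the only common zero of $u(u+v^2)$ and $u+v^2-u^2v$. On the line $W=0$, the coefficients $UV^2$ and $U^3+V^3$ have no common zero. Hence the origin is the only singular point in $\mathbb{P}^2_\C$, and the strong separatrix is the only analytic invariant branch through it. An irreducible invariant algebraic curve would then be nonsingular, with self-intersection zero by the index formula of \cite{Cam-S}. There is no such curve in $\mathbb{P}^2_\C$.
\end{proof}

\section{Invariant Surfaces of the Pull-back}
Here we reduce Theorem \ref{teo:main} to a general statement about admissible forms, whose two parts are established in Sections \ref{sec:point} and \ref{sec:weak}.

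Fix an admissible form $\Omega$ of degree $d$, with weak solution $\psi$. We consider the map
$$
\Phi=(f,g,h)=(xy^2,\ x^3+y^3z,\ x^2+y^4)
$$
and the integrable polynomial one-form $\varpi=\Phi^*\Omega$. The zero set of $\Phi$ is the line $\Gamma=(x=y=0)$. The two charts of the blowing-up of $\Gamma$ will be written as
$$
\pi(s,w,y)=(sy,\ y,\ w-s^3),\qquad \sigma(x,t,z)=(x,\ tx,\ z).
$$
The point $p$ of the Introduction is the origin of the first chart, where we have
\begin{equation}
\label{eq:Q}
\Phi\circ\pi=y^2Q,\qquad Q(s,w,y)=(sy,\ wy,\ s^2+y^2).
\end{equation}

\begin{rem}
\label{rem:finite}
The map $(s,w)\mapsto[s:w:s^2+1]$ has finite fibers. Therefore $y=0$ is the only curve contracted by the rational self-map of $\mathbb{P}^2_\C$ defined by $Q$.
\end{rem}

\begin{lema}
The zero set of $\varpi$ has codimension at least two.
\end{lema}

\begin{proof}
The fibers of $[f:g:h]:\C^3\setminus\Gamma\to\mathbb{P}^2_\C$ have dimension at most one. Outside $y=0$, this follows from Equation \ref{eq:Q} and Remark \ref{rem:finite}. On $y=0$, the map is $[0:x:1]$. If $\varpi$ vanished on an irreducible algebraic surface, the image of that surface would be dense in a curve or in the plane, and $\Omega$ would restrict to zero on it. In both cases $\Omega$ would have an algebraic solution.
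\end{proof}

Thus $\varpi$ generates a foliation on $(\C^3,0)$, which we denote by $\mathcal{F}_\Omega$.

\begin{defin}
Let $F\in\C[[x,y,z]]$ be irreducible and let $m$ be the largest integer such that $F\in(x,y)^m$. We say that $F$ \emph{avoids $p$} if the coefficient of $y^m$ in $F$ is nonzero.
\end{defin}

This coefficient is the value at $p$ of the strict transform $y^{-m}F\circ\pi$.

\begin{prop}
\label{prop:transfer}
For any admissible form $\Omega$, the following properties hold:
\begin{enumerate}
\item[a)] All the formal invariant surfaces of $\mathcal{F}_\Omega$ avoid $p$.
\item[b)] Exactly one formal invariant surface of $\mathcal{F}_\Omega$ avoids $p$. It is convergent if and only if $\psi$ is convergent.
\end{enumerate}
\end{prop}

The foliation in Theorem \ref{teo:main} is $\mathcal{F}_{\Omega_0}$. Hence the theorem is a consequence of Proposition \ref{prop:transfer} and Lemma \ref{lema:omega0}.

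\section{The Homogeneous Point}
\label{sec:point}
We prove Proposition \ref{prop:transfer} a) by taking initial forms at $p$. Put $\Theta=Q^*\Omega$. It is a projective form in $s,w,y$, and Equation \ref{eq:Q} gives $\pi^*\varpi=y^{2d+4}\Theta$.

\begin{lema}
\label{lema:cone}
Let $G\in\C[[s,w,y]]$ be a series that divides $\Theta\wedge dG$ and is not a multiple of $y$. Then $G$ is a unit.
\end{lema}

\begin{proof}
Suppose that $G(0)=0$. Given a rational number $\lambda\geq1$, we assign the weights $1,1,\lambda$ to $s,w,y$ and to their differentials, and we write $\In_\lambda$ for the part of lowest weight. The form $\In_\lambda\Theta\wedge d\In_\lambda G$ is either zero or equal to $\In_\lambda(\Theta\wedge dG)$. In both cases it is a multiple of $\In_\lambda G$. By Remark \ref{rem:factors}, each irreducible factor $P$ of $\In_\lambda G$ satisfies
\begin{equation}
\label{eq:initial}
P \ \text{ divides }\ \In_\lambda\Theta\wedge dP.
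\end{equation}

Take first $\lambda=1$, so that $\In_1\Theta=\Theta$. If the curve $P=0$ were different from $y=0$, its image under $Q$ would be a curve, by Remark \ref{rem:finite}. That curve would give an algebraic solution of $\Omega$. Therefore, up to a constant, we have $\In_1G=y^k$ with $k\geq1$.

Since $y$ does not divide $G$, there are monomials $s^iw^jy^l$ in $G$ with $l<k$. Let now $\lambda$ be the minimum of $(i+j)/(k-l)$ over these monomials. We have $\lambda>1$. The polynomial $\In_\lambda G$ is monic of degree $k$ in $y$ and it is not $y^k$. Hence it has an irreducible factor $P\neq y$ that is quasi-homogeneous and monic of positive degree in $y$.

Let us compute $\In_\lambda\Theta$. We have $\Theta=(s^2+y^2)^{d+2}(A\,du+B\,dv)$, where
$$
u=\frac{sy}{s^2+y^2},\qquad v=\frac{wy}{s^2+y^2}.
$$
Both functions have the positive weight $\lambda-1$, and their initial parts are $y/s$ and $wy/s^2$. So only the linear term $u\,dv$ contributes, and we get
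$$
\In_\lambda\Theta=s^{2d+4}\,\frac ys\ d\Big(\frac{wy}{s^2}\Big).
$$
The value of this form on the vector field $R=s\,\partial/\partial s+w\,\partial/\partial w+\lambda y\,\partial/\partial y$ is $(\lambda-1)s^{2d+1}wy^2$. We contract Equation \ref{eq:initial} with $R$. Since $R(P)$ is a multiple of $P$, we find that $P$ divides $s^{2d+1}wy^2\,\partial P/\partial y$. This is impossible, because $P$ is irreducible, monic in $y$ and different from $y$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:transfer} a)]
Let $F$ define a formal invariant surface and write $F\circ\pi=y^mG$, with $G$ prime to $y$. Pulling back the invariance condition, we see that $G$ divides $y^{2d+4+m}\,\Theta\wedge dG$, and hence it divides $\Theta\wedge dG$. By Lemma \ref{lema:cone} we have $G(0)\neq0$, that is, $F$ avoids $p$.
\end{proof}

\section{Prolongation of the Weak Separatrix}
\label{sec:weak}
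We turn to Proposition \ref{prop:transfer} b). Put $\xi=u-\psi(v)$. By Equation \ref{eq:weak}, the series $A\psi'+B$ is a multiple of $\xi$. Its linear part is $u$, and therefore
\begin{equation}
\label{eq:xi}
\omega=A\,d\xi+\xi E\,dv,
\end{equation}
where $E$ is a unit of $\C[[u,v]]$. In the chart $\sigma$, the functions $u=f/h$ and $v=g/h$ are
\begin{equation}
\label{eq:uv}
u=\frac{xt^2}{1+x^2t^4},\qquad v=\frac{x(1+t^3z)}{1+x^2t^4}.
\end{equation}
It follows that $\xi=xK$, where $K\in\C[[x,t,z]]$ satisfies $K(0,t,z)=t^2$ and $\partial K/\partial x(0)=-c\neq0$. In particular, $K$ is irreducible and prime to $x$. Let
$$
T=t^2+\alpha(x,z)\,t+\beta(x,z)
$$
be the Weierstrass polynomial of $K$. We define
$$
H=y^2+\alpha(x,z)\,xy+\beta(x,z)\,x^2,
$$
so that $H\circ\sigma=x^2T$. Since $K(x,t,0)$ is even in $t$, the series $\alpha$ is a multiple of $xz$, and $H$ is equal to $y^2-cx^3$ up to terms of order at least four.

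\begin{lema}
\label{lema:existence}
The series $H$ defines a formal invariant surface of $\mathcal{F}_\Omega$ that avoids $p$.
\end{lema}

\begin{proof}
We claim that $H$ divides a series $G\in\C[[x,y,z]]$ if and only if $K$ divides $G\circ\sigma$. Indeed, let $r_1(x,z)y+r_0(x,z)$ be the remainder of the Weierstrass division of $G$ by $H$. Then $r_1xt+r_0$ is the remainder of the division of $G\circ\sigma$ by $T$, which proves the claim. In particular, the ideal $(H)$ is prime. It is clear that $H$ avoids $p$.

Let $\tilde\omega$ be the pull-back of $\omega$ by the map in Equation \ref{eq:uv}; we have $\sigma^*\varpi=(h\circ\sigma)^{d+2}\tilde\omega$. By Equation \ref{eq:xi}, the series $xK$ divides $\tilde\omega\wedge d(xK)$. Thus $K$ divides $\tilde\omega\wedge dK$, and so it divides $\sigma^*(\varpi\wedge dH)$. The jacobian determinant of $\sigma$ is $x$, which is prime to $K$. Hence $K$ divides $G\circ\sigma$ for each coefficient $G$ of $\varpi\wedge dH$. By the claim, $H$ divides $\varpi\wedge dH$.
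\end{proof}

\begin{lema}
\label{lema:uniqueness}
If $F$ defines a formal invariant surface of $\mathcal{F}_\Omega$ that avoids $p$, then $(F)=(H)$.
\end{lema}

\begin{proof}
Suppose that $F$ does not divide $H$. It does not divide $x$ either, since it avoids $p$, and it does not divide a partial derivative of $F$ of lowest order. By curve selection, there is an arc $\gamma=(x(\tau),y(\tau),z(\tau))$ such that
$$
F(\gamma)=0,\qquad x(\tau)\neq0,\qquad H(\gamma)\neq0,
$$
and the gradient of $F$ is nonzero along $\gamma$. By invariance, $\varpi$ is a multiple of $dF$ along $\gamma$, over the field $\C((\tau))$. Hence $\gamma^*\varpi=0$.

If we had $\ord y<\ord x$, the monomial $y^m$ would have smaller order along $\gamma$ than all the other monomials of $F$, against $F(\gamma)=0$. Thus $t=y/x$ belongs to $\C[[\tau]]$. Equation \ref{eq:uv} gives an arc $(u(\tau),v(\tau))$ on which $\omega$ vanishes, and
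$$
0<\ord v=\ord x\leq\ord u.
$$
If $\xi$ were nonzero on this arc, Equation \ref{eq:xi} would give
$$
A(u,v)\,\xi'/\xi=-E(u,v)\,v'.
$$
The left hand side has order at least $2\ord v-1$ and the right hand side has order $\ord v-1$, which is absurd. Therefore $u=\psi(v)$. This implies that $\ord u=2\ord x$, and hence $t(0)=0$. We can then substitute $(x,t,z)$ in $K$, and we obtain zero. So $H(\gamma)=0$, contrary to the choice of $\gamma$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{prop:transfer} b)]
After Lemmas \ref{lema:existence} and \ref{lema:uniqueness}, only the convergence remains. If $\psi$ converges, so do $K$, $T$ and $H$. Conversely, if the ideal $(H)$ is convergent, the Weierstrass polynomials $H$ and $T$ converge. Since $\partial T/\partial x(0)\neq0$, the equation $T(x,t,0)=0$ has a convergent solution $x(t)$, which is nonzero. Substituting it in Equation \ref{eq:uv}, with $z=0$, we get convergent series $u(t)$ and $v(t)\neq0$ such that $u(t)=\psi(v(t))$. After an analytic change of parameter, $v$ is a power of $t$. We conclude that $\psi$ converges.
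\end{proof}

This establishes Proposition \ref{prop:transfer} and, with it, Theorem \ref{teo:main}.

\section{Galois Conjugate Foliations}
\label{sec:galois}
In order to prove Theorem \ref{teo:galois}, we look for two conjugate admissible forms, only one of which has a convergent weak solution.

Let $\mathcal A$ be the affine space of projective forms of degree six such that $A$ and $B-u$ have order at least two. It is defined over $\mathbb Q$ and it contains all the forms $A\,du+B\,dv$ of this type with $\deg A,\deg B\leq6$. We take affine coordinates $(a,c)\in\C^N\times\C$ on $\mathcal A$, defined over $\mathbb Q$, such that varying $c$ only changes the term $-cv^2dv$. A point is \emph{generic} if its coordinates are algebraically independent over $\mathbb Q$.

The space $\mathcal A$ contains the linear equations
$$
\omega_{b,c}=-v^2(1-bv)\,du+\big((1-bv)u-cv^2-v^3\big)\,dv.
$$
Their coordinates are $(a(b),c)$, where $b\mapsto a(b)$ is an affine parametrization of a line. For these equations we can make a computation that goes back to Briot and Bouquet. The weak solution $\psi=\sum\psi_kv^k$ satisfies $\psi_2=c$ and $\psi_k-(k-1)\psi_{k-1}=(bc+1)b^{k-3}$, for $k\geq3$. Hence, for $0<|b|<1$, we have
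$$
\lim_{k\to\infty}\frac{\psi_k}{(k-1)!}=c+(bc+1)\,\frac{e^b-1-b}{b^2}.
$$
If $\psi$ converges this limit is zero, which means that
\begin{equation}
\label{eq:exp}
c=\frac1{e^b-1}-\frac1b.
\end{equation}

\begin{lema}
\label{lema:divergent}
There is a generic point of $\mathcal A$ that is admissible and has a divergent weak solution.
\end{lema}

\begin{proof}
We show that each of the three properties holds on a residual set. This is clear for being generic.

The map $[UW+U^2:VW+V^2:W^2]$ is a finite endomorphism of $\mathbb{P}^2_\C$, tangent to the identity at the origin of the chart $W=1$. The pull-back of $\Omega_0$ by this map belongs to $\mathcal A$. It has no algebraic solution, since the image of a solution would be a solution of $\Omega_0$. On the other hand, the forms with an algebraic solution of a given degree make up a Zariski closed set \cite{Jou}: divisibility of $\Omega\wedge dP$ by $P$ is a closed condition, and $P$ varies in a projective space. Hence the admissible forms are residual in $\mathcal A$.

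The coefficient $\psi_k$ of the weak solution is a polynomial on $\mathcal A$ of degree at most $k-1$. Indeed, Equation \ref{eq:weak} expresses $\psi$ as a combination of the series $\psi^iv^j$ and $\psi^iv^j\psi'$, for $i+j\geq2$, whose coefficients are affine functions on $\mathcal A$. By induction, the coefficient of $v^k$ in each of these series has degree at most $k-i-j\leq k-2$. The weak solution of $\omega_{b,c}$ diverges when Equation \ref{eq:exp} fails. By Lemma \ref{lema:dichotomy}, the weak solution diverges on a residual subset of $\mathcal A$.
\end{proof}

It is known from the work of Martinet-Ramis \cite{Mar-R} that the convergence of the weak separatrix is an analytic condition. In the next proof we obtain directly the part of this fact that we need.

\begin{lema}
\label{lema:convergent}
There is a generic point of $\mathcal A$ with a convergent weak solution.
\end{lema}

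\begin{proof}
For $i=0,1$, let $\mathcal B_i$ be the Banach space of the series $\sum_{k\geq2}\eta_kv^k$ such that $\sum k^i|\eta_k|<\infty$. The left hand side of Equation \ref{eq:weak} defines a holomorphic map $\mathcal B_1\times\mathcal A\to\mathcal B_0$. It vanishes at the point given by $\psi=-v^2/2$ and $\omega_{0,-1/2}$. Its differential at that point, with respect to $(\psi,c)$, is
$$
L:\mathcal B_1\times\C\to\mathcal B_0,\qquad L(\eta,\kappa)=\eta-v^2\eta'-\kappa v^2.
$$
If $L(\eta,\kappa)=0$, then $\eta_k=(k-1)!\,\kappa$, so that $\kappa=0$ and $\eta=0$. Given $r\in\mathcal B_0$, a solution of $L(\eta,\kappa)=r$ is
$$
\eta_k=-\sum_{j>k}\frac{(k-1)!}{(j-1)!}\,r_j,\qquad \kappa=\eta_2-r_2.
$$
We have $\sum k|\eta_k|\leq2\sum|r_j|$, because $\sum_{1\leq k<j}k!\leq2\,(j-1)!$. Thus $L$ is an isomorphism. By the implicit function theorem, there is a holomorphic function $C(a)$, on a ball centered at $a(0)$, such that the weak solution at $(a,C(a))$ converges.

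Suppose that $P(a,C(a))$ vanishes identically for a nonzero polynomial $P$. Take affine coordinates in which the line $\{a(b)\}$ is $a_2=\cdots=a_N=0$. We divide $P$ by the largest possible power of $a_N$ and we put $a_N=0$; then we do the same with $a_{N-1},\ldots,a_2$. We obtain a nontrivial polynomial relation between $b$ and $C(a(b))$. But $C(a(b))$ is given by Equation \ref{eq:exp}, and that function is transcendental, since it has infinitely many poles.

Hence no such $P$ exists. By Baire's theorem, there is a point $(a,C(a))$ at which no nonzero polynomial with rational coefficients vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:galois}]
Take $\Omega$ as in Lemma \ref{lema:convergent} and $\Omega'$ as in Lemma \ref{lema:divergent}. Both are generic, so there is an automorphism of $\C$ that sends $\Omega$ to $\Omega'$. Such automorphisms preserve admissibility, and thus $\Omega$ is also admissible. Since $\Phi$ has integer coefficients, the forms $\Phi^*\Omega$ and $\Phi^*\Omega'$ are conjugate. By Proposition \ref{prop:transfer}, the foliation $\mathcal{F}_\Omega$ has a convergent invariant surface and $\mathcal{F}_{\Omega'}$ has none.
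\end{proof}

\section{The Case of Vector Fields}
\label{sec:fields}
It remains to prove Theorem \ref{teo:ranks}. We first give a vector field on $(\C^3,0)$ and then we raise the ambient dimension.

\subsection{Dimension Three}
As in \cite{Gom-L}, we start from a quadratic vector field with few characteristic directions. Ours induces $\Omega_0$ on $\mathbb{P}^2_\C$, up to a linear change of coordinates. Its only characteristic direction is degenerate; other germs with only degenerate directions, and their formal invariant curves, are studied by Mongodi-Ruggiero in \cite{Mon-R}.

\begin{prop}
\label{prop:three}
For $\varepsilon\neq0$, the vector field
$$
X_\varepsilon=(xz+y^2+2xy)\frac{\partial}{\partial x}+(2y^2-\varepsilon x^2+z^3)\frac{\partial}{\partial y}+(2yz+\varepsilon xy)\frac{\partial}{\partial z}
$$
has an isolated zero at the origin and exactly one formal separatrix. This separatrix diverges for every $\varepsilon$ in a residual subset of $\C$.
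\end{prop}

\begin{proof}
Let $\gamma=(x,y,z)$ be an arc such that $X_\varepsilon(\gamma)=\lambda\gamma'$, with $\lambda\in\C((\tau))$ possibly zero. The quadratic part of $X_\varepsilon$ is radial on the tangent line of $\gamma$. This condition reads
$$
x(xz+y^2)=0,\qquad \varepsilon x^3+y(xz+y^2)=0,
$$
so the tangent line is $x=y=0$. Then $z\neq0$, and the series $u=x/z$ and $v=y/z$ vanish at $\tau=0$. For the derivation $\delta=(\lambda/z)\,d/d\tau$, we have
\begin{equation}
\label{eq:system}
\delta u=u+v^2-\varepsilon u^2v,\qquad \delta v=z-\varepsilon u(u+v^2),\qquad \delta z=zv(2+\varepsilon u).
\end{equation}
By the third equality, we have $v=0$ if and only if $\delta=0$. In that case the first two equalities give $u=z=0$, which is false. Hence $v\neq0$ and $\lambda\neq0$. In particular, there is no curve of zeros through the origin.

Put $\nu=\ord v$. The third equality shows that $\delta$ raises positive orders exactly by $\nu$. The first one then gives $(u/v^2)(0)=-1$, and the second one gives $\ord z=2\nu$. The quotient of $\delta z/z$ by $\delta v/v$ has therefore the value $2$ at $\tau=0$. By Equation \ref{eq:system}, it also has the value $(2v^2/z)(0)$. Thus we can write
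$$
u=v^2(\alpha-1),\qquad z=v^2(1+\beta),\qquad \alpha,\beta\in\tau\C[[\tau]].
$$
We choose the parameter so that $v=\tau^\nu$, and we put
$$
\theta=v\,\frac{d}{dv},\qquad P=1+\beta-\varepsilon v^2\alpha(\alpha-1).
$$
The second equality in Equation \ref{eq:system} says that $\delta=vP\theta$, and the other two become
\begin{equation}
\label{eq:fixed}
\begin{aligned}
\alpha&=vP\,(\theta\alpha+2\alpha-2)+\varepsilon v^3(\alpha-1)^2,\\
\beta&=(\theta+2)^{-1}\big(\varepsilon v^2(\alpha-1)(1+2\alpha+\beta)/P\big).
\end{aligned}
\end{equation}
The right hand side is a contraction for the $\tau$-adic distance on pairs of series of positive order. Hence there is a unique solution, and it consists of power series in $v$. Conversely, this solution gives an invariant curve $(uz,vz,z)$. So there is exactly one formal separatrix. If it is convergent, we can take $\gamma$ convergent, and then $\alpha(v)$ converges.

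The contraction preserves the pairs of series $\sum_{k\geq1}p_k(\varepsilon)v^k$, where $p_k$ is a polynomial of degree at most $k$. Thus $\alpha$ is of this type. For $\varepsilon=0$, Equation \ref{eq:fixed} gives $\beta=0$ and $\alpha=-\sum_{k\geq1}(k+1)!\,v^k$, which diverges. We conclude by Lemma \ref{lema:dichotomy}.
\end{proof}

\subsection{Raising the Dimension}
The inductive step is the following one.

\begin{prop}
\label{prop:raise}
Assume that there is a polynomial vector field $X$ on $\C^m$ with an isolated zero at the origin and without convergent separatrix. Then there is a vector field on $\C^{m+1}$ with the same properties that has a formal separatrix.
\end{prop}

We regard $X=(X_1,\ldots,X_m)$ as a finite map germ from $(\C^m,0)$ to itself, of degree $\mu$. Choose a vector $\mathbf e\neq0$ such that the germ of the line $\C\mathbf e$ is not contained in the discriminant. There are an integer $k\geq1$ and $\mu$ distinct convergent arcs $\xi_j(t)$ such that
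$$
X(\xi_j)=t^k\mathbf e,\qquad \det DX(\xi_j)\neq0.
$$
Take $l$ so large that the $\xi_j$ are distinct modulo $t^l$ and the matrices $G_j=t^lDX(\xi_j)^{-1}$ are holomorphic. As in Tougeron's implicit function theorem \cite{Tou}, we write
$$
X(\xi_j+t^lG_j\eta)=t^k\mathbf e+t^{2l}\big(\eta+O(|\eta|^2)\big)
$$
and we invert the last parenthesis as a function of $\eta$. We obtain holomorphic germs $\Xi_j(t,y)$, with $y\in(\C^m,0)$, such that
\begin{equation}
\label{eq:inverse}
X(\Xi_j(t,y))=t^k\mathbf e+t^{2l}y,\qquad \Xi_j\equiv\xi_j \mod t^l.
\end{equation}

\begin{rem}
\label{rem:all}
Let $y$ be a vector of formal Puiseux series in $t$ of positive order. The $\Xi_j(t,y)$ are $\mu$ distinct Puiseux solutions of positive order of $X(x)=t^k\mathbf e+t^{2l}y$. There are no others, because $\C[[x]]$ is a free module of rank $\mu$ over $\C[[X_1,\ldots,X_m]]$.
\end{rem}

Fix $N$ such that $kN>2l$. To a polynomial $q(w)$ we associate the vector field
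$$
Y_q=\sum_{i=1}^m\Big(X_i(x)-\big(w+w^{N+1}q(w)\big)\mathbf e_i\Big)\frac{\partial}{\partial x_i}+w^{N+1}\frac{\partial}{\partial w}.
$$
It has an isolated zero at the origin. Its separatrices in $w=0$ are those of $X$, so none of them converges. Put $w=t^k$ and $\theta=w\,d/dw$. The other formal separatrices are given by the Puiseux solutions of positive order of
\begin{equation}
\label{eq:slow}
X(x)=w\mathbf e+w^N\big(wq(w)\mathbf e+\theta x\big).
\end{equation}
By Equation \ref{eq:inverse} and Remark \ref{rem:all}, these solutions are the series $x=\Xi_j(t,y)$, where
\begin{equation}
\label{eq:y}
y=t^{kN-2l}\big(wq(w)\mathbf e+\theta\,(\Xi_j(t,y))\big).
\end{equation}
This is again a fixed point equation for a $t$-adic contraction. Hence Equation \ref{eq:slow} has exactly $\mu$ solutions $x_j(t;q)$ of positive order. They are power series in $t$, and their coefficient of $t^i$ is a polynomial of degree at most $i$ in the coefficients of $q$.

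\begin{lema}
\label{lema:someq}
For each $j$ there is a polynomial $q$ such that $x_j(t;q)$ diverges.
\end{lema}

\begin{proof}
Assume the contrary. Then $J(t)=DX(x_j(t;0))$ is holomorphic on a disc $|t|<2\rho$. For an integer $M>N$, let $\eta$ be the derivative of $x_j(t;bw^{M-N-1})$ with respect to $b$, at $b=0$. It converges by Lemma \ref{lema:dichotomy}. Differentiating Equations \ref{eq:slow} and \ref{eq:y}, we get
$$
J\eta=w^M\mathbf e+w^N\theta\eta,\qquad \ord_t\eta\geq kM-2l.
$$
This linear system has no singular point in $0<|t|<2\rho$, so $\eta$ is holomorphic on the whole disc $|t|<2\rho$.

We use the norm $\|\sum c_it^i\|=\sum|c_i|\rho^i$. The order of $w^N\theta\eta$ is greater than $kM$. Thus the coefficient of $t^{kM}$ in $J\eta$ is $\mathbf e$, and $\rho^{kM}|\mathbf e|\leq\|J\|\,\|\eta\|$. Since $\theta t^i=(i/k)t^i$, we deduce that
$$
\rho^{kN}(M-2l)\,\|\eta\|\leq\|w^N\theta\eta\|\leq\|J\|\,\|\eta\|+\rho^{kM}|\mathbf e|\leq2\,\|J\|\,\|\eta\|.
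$$
Now $\eta\neq0$, while $\rho$ and $J$ do not depend on $M$. We obtain a contradiction for $M$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:raise}]
Take a finite dimensional vector space of polynomials that contains, for each $j$, a polynomial given by Lemma \ref{lema:someq}. By Lemma \ref{lema:dichotomy}, each $x_j(t;q)$ diverges for $q$ in a residual subset of this space. For $q$ in the intersection of these subsets, the vector field $Y_q$ has formal separatrices and all of them diverge.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:ranks}]
Propositions \ref{prop:three} and \ref{prop:raise} give the case $r=1$, for every $n\geq3$. If $r=n-1$, we take the cylinder over the foliation of Theorem \ref{teo:main}. If $1<r<n-1$, we take the cylinder over the vector field just constructed on $\C^{n-r+1}$. In both cases, the cylinder over a formal separatrix is a formal separatrix. A convergent separatrix would be invariant under the translations in the added variables. It would then be the cylinder over a convergent separatrix of the initial foliation, and there is none.
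\end{proof}

\end{document}
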